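\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\lin}{\mathrm{lin}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}

\title[Landau damping on negatively curved surfaces]{Nonlinear versus linear Landau damping on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Vlasov--Poisson system on a closed surface of negative curvature, near a Maxwellian or any other monotone radial equilibrium. For perturbations that are small together with finitely many derivatives, we prove that the field decays like $t^{-2}$ and that the distribution converges weakly to a new equilibrium. No condition is imposed near zero velocity. On negatively curved surfaces this settles the problems left open by Chaubet, Han-Kwan and Rivi\`ere: the Poisson interaction, slow particles, and nontrivial equilibria.

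Dimension two is critical, in that the nonlinearity never becomes negligible. On hyperbolic surfaces we show that it improves the damping. On average over logarithmic time, a small nonlinear solution is much smaller than the linearized solution with the same data.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a continuum of chaotic systems coupled through a mean field. Section~\ref{s:results} gives the details. In outline, the setting is as follows.
\begin{itemize}
\item Particles move on a closed surface $\Sigma$ of negative curvature, and the state is their density $f$ on the tangent bundle $T\Sigma$.
\item Without interaction they follow geodesics. This motion mixes each level set of the speed exponentially, at a rate proportional to the speed.
\item The coupling is the Coulomb or Newton field $E$ that the particles generate. Every density depending only on the speed is an equilibrium.
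\end{itemize}
We ask three questions about small perturbations of a stable equilibrium.
\begin{itemize}
\item \textbf{Damping.} Does $E$ tend to zero when only finitely many derivatives of the perturbation are small?
\item \textbf{Relaxation.} Does $f$ converge to an equilibrium?
\item \textbf{Linearization.} Does the linearized equation give the size of $E$ correctly for all times?
\end{itemize}
Theorems~\ref{t:damping} and~\ref{t:limit} answer the first two questions positively. Theorem~\ref{t:enhanced} answers the third negatively, in constant curvature.

On the flat torus the decay of $E$ is Landau damping. Mouhot and Villani \cite{MV} proved it for analytic and Gevrey data; see also \cite{BMM}. In finite regularity one meets travelling waves \cite{LZ} and chains of plasma echoes \cite{Bed}. There are positive results in finite regularity for interactions with finitely many Fourier modes \cite{FR}, and in the whole space, where particles disperse \cite{BMM2,HNR}. The Euclidean plane is treated in \cite{HNX,IN}. Free transport on noncompact hyperbolic manifolds is studied in \cite{VV}.

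The closest work is that of Chaubet, Han-Kwan and Rivi\`ere \cite{CHR}. On a closed manifold with Anosov geodesic flow they prove exponential damping in finite regularity, under three restrictions. The interaction kernel is smooth, the data vanish near zero velocity, and the equilibrium is $f=0$. They list the removal of each restriction as an open problem. We remove all three on negatively curved surfaces.

Surfaces are the critical case. In dimension $d$, the particles slower than $1/t$ are not yet mixed at time $t$, and they fill a phase volume $t^{-d}$. For $d=2$ the field therefore has size $t^{-2}$. Such a force displaces a particle by the same amount during every time interval $[T,2T]$. In addition, every dyadic range of speeds between $1/t$ and $1$ can respond to the field with the same strength. Each of these facts costs a factor $\log t$ in an expansion around free transport. Theorem~\ref{t:enhanced} shows that the solution really does leave the linear regime.

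Our approach comes from the theory of globally coupled maps \cite{Kel,BKST,BLS}, whose analogy with the Vlasov equation was noted in \cite{CHR}. B\'alint, Keller, S\'elley and T\'oth \cite{BKST} treat a singular coupling, for which the derivative of the coupled map is only as regular as the density. The Poisson coupling has the same feature. Their method has three parts. They regard the nonlinear evolution as a sequence of expanding maps, confine it to a class of regular densities, and compare it with a fixed mixing system, placing the derivative lost in the comparison on a smoother object. In our setting the expanding map sends the initial velocity of a particle to its position at time $t$. Its distortion stays under control for the critical force $t^{-2}$, although we have no uniform control of the derivatives of $f$.

The comparison is made separately for each speed $r$ and each spatial frequency $N$. If $N\le(rt)^{7/4}$, we switch the field off in many short time windows, which allows free mixing to act. What remains is the linear response of the current radial profile. We sum it over all speeds by Plancherel's theorem in time, and so avoid the logarithm. If $N\ge(rt)^{7/4}$, we use no mixing, and gain regularity by averaging twice along trajectories.

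Several ingredients are classical. Using the initial position as integration variable goes back to Bardos and Degond \cite{BD}, and was applied to Landau damping in \cite{HNR}. Lemma~\ref{l:averaging} is a long-time dual form of velocity averaging \cite{GLPS}. The linear stability argument adapts that of Penrose \cite{Pen}.

Section~\ref{s:results} states the results. Sections~\ref{s:proof1}, \ref{s:proof2} and~\ref{s:proof3} prove the three theorems. Section~\ref{s:remarks} discusses the choice of norm and some open problems.

\section{The model and main results}\label{s:results}

Let $\Sigma$ be a smooth closed connected Riemannian surface with Gauss curvature $\kappa<0$. Let $\lambda_1$ be the first positive eigenvalue of $-\Delta$. We write $\nabla_x,\nabla_v$ for the horizontal and vertical derivatives on $T\Sigma$, and $\varphi_s$ for the geodesic flow. The Vlasov--Poisson system is
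\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla\Phi,\qquad-\Delta\Phi=\varsigma\rho .
\end{equation}
Here $\rho$ is $\int f\,dv$ minus its mean, and $\Phi$ has mean zero. The sign is $\varsigma=1$ for a plasma and $\varsigma=-1$ for gravitation. A function on $T\Sigma$ is \emph{radial} if it depends only on $|v|$. The \emph{radial average} of a function is its average over each level set of $|v|$ in $T\Sigma$.

Fix $c_*>0$ and an integer $k\ge60$, and put $n_0=200k^2$. We assume:
\begin{enumerate}
\item[(M)] $\mu:\mathbb R\to[0,\infty)$ is smooth, even and nonincreasing on $[0,\infty)$, and $\mu^{(j)}(p)=O(e^{-c_*p^2})$ for every $j\ge0$. If $\varsigma=-1$, then $2\pi\mu(0)<\lambda_1$.
\item[(F)] The initial state is $f_0=\mu(|v|)+g_0$, where $g_0\in C^{n_0}(T\Sigma)$ and
\[
\eps:=\max_{j\le n_0}\ \sup e^{c_*|v|^2}|\nabla_{x,v}^jg_0|<\infty .
\]
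\end{enumerate}
For a plasma, (M) allows Maxwellians of any density and temperature. The extra condition for gravitation is the Jeans condition. The case $\mu=0$ is allowed. Solutions are understood in the weighted Sobolev class described in Section~\ref{ss:boot}.

\begin{theo}\label{t:damping}
There are $\eps_0,C>0$ such that, if $\eps\le\eps_0$, then \eqref{VP} has a unique global solution with initial state $f_0$, and
\[
\|E(t)\|_{C^{k-2}}\le C\eps(1+t)^{-2}\qquad\text{for all }t\ge0.
\]
\end{theo}

The distribution itself relaxes in the weak sense.

\begin{theo}\label{t:limit}
For each of these solutions there is a radial function $f_\infty$, with $|f_\infty-\mu|\le C\eps$, such that for every $\psi\in C^1_c(T\Sigma)$,
\[
\Big|\iint(f(t)-f_\infty)\psi\,dx\,dv\Big|\le C_\psi\,\eps(1+t)^{-1}.
\]
\end{theo}

Let $\rho^{\lin}$ be the density for \eqref{VP} linearized at $\mu$, with initial perturbation $g_0$. To compare it with $\rho$, we measure the coefficient of $t^{-2}$ by
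\[
\mathfrak M(\rho)=\limsup_{t\to\infty}\frac1{\log t}\int_1^t\|s^2\rho(s)\|_{L^2}^2\,\frac{ds}s .
\]

\begin{theo}\label{t:enhanced}
Suppose that $\kappa\equiv-1$.
\begin{enumerate}
\item[(a)] If $g_0(\cdot,0)$ is not constant, then $\mathfrak M(\rho^{\lin})>0$.
\item[(b)] For the nonlinear solutions, $\mathfrak M(\rho)=o(\eps^2)$ as $\eps\to0$, uniformly in $g_0$.
\end{enumerate}
\end{theo}

Thus, if we fix $g_0$ as in (a) and scale it to zero, then $\mathfrak M(\rho)/\mathfrak M(\rho^{\lin})\to0$. On bounded time intervals the rescaled nonlinear solutions converge to the linear one. Hence (a) also shows that $(1+t)^{-2}$ in Theorem~\ref{t:damping} cannot be replaced by a fixed function that is $o(t^{-2})$.

\section{Proof of Theorem \ref{t:damping}}\label{s:proof1}

We write $A\lesssim B$ if $A\le CB$, with $C$ independent of $\eps$ and of all times, speeds and frequencies. The only input from ergodic theory is exponential mixing, due to Dolgopyat \cite{Dol} and Liverani \cite{Liv}. There is $c>0$ such that, for the normalized Liouville measure on the unit tangent bundle,
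\begin{equation}\label{mixing}
\Big|\int h_1\,(h_2\circ\varphi_a)-\int h_1\int h_2\Big|\lesssim e^{-c|a|}\|h_1\|_{C^1}\|h_2\|_{C^1}.
\end{equation}

\subsection{An invariant class of densities}\label{ss:boot}

The local theory for $g=f-\mu$ is the usual energy method, which we recall. Take up to $k+1$ derivatives $\nabla_x$ and $\langle v\rangle\nabla_v$, and measure them in $L^2$ with the weight $e^{b(t)\langle v\rangle}$. Their commutators with $v\cdot\nabla_x$ have coefficients $O(\langle v\rangle)$, which are absorbed by letting $b(t)$ decrease linearly. By (F), $b(0)$ can be as large as we like. This gives a unique solution, which continues as long as $\int\|E\|_{H^{k+1}}dt$ is finite. For any given $T_*$ and small $\eps$, it exists on $[0,2T_*]$ and satisfies
\begin{equation}\label{local}
\|\rho(t)\|_{H^k}+\|\partial_t\rho(t)\|_{H^k}\le C(T_*)\eps\qquad(t\le2T_*).
\end{equation}

For $a\in\mathbb R$ put
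\[
\cS(a)\Phi(y)=\int_{|\omega|=1}\Phi(\exp_y(a\omega))\,d\omega .
\]
Let $\beta$ be a radial profile. The solution of $\partial_th+v\cdot\nabla_xh=\nabla\Phi\cdot\nabla_v\beta$ with $h(0)=0$ has density
\begin{equation}\label{K}
\cK[\beta]\Phi(t)=\int_0^tK[\beta](s)\Phi(t-s)\,ds,\qquad K[\beta](s)=-\int_0^\infty\beta'(p)\,p\,\cS'(ps)\,dp .
\end{equation}
Let $I_1=[0,2]$, and $I_T=[T,2T]$ for $T=2,4,8,\dots$. Define
\[
\|\rho\|_{T,j}=T^{3/2}\|\rho\|_{L^2(I_T;H^j)},\qquad[\rho]_T=\|\rho\|_{T,k}+\|t\partial_t\rho\|_{T,k-3}.
\]
We work on a finite interval $[0,t^*]$ on which the solution exists, and all time intervals are intersected with it. Put
\[
\cN=\rho-\cK[\mu]\Phi .
\]

\begin{prop}\label{p:linear}
We have $\sup_T[\rho]_T\lesssim\sup_T[\cN]_T$.
\end{prop}

\begin{prop}\label{p:nonlinear}
There are $\delta_0,T_0>0$ with the following property. If $\eps\le\delta\le\delta_0$ and $\sup_T[\rho]_T\le\delta$, then
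\[
[\cN]_T\lesssim\eps+\delta^2+\delta T^{-1/6}\qquad(T\ge T_0).
\]
\end{prop}

These propositions imply Theorem~\ref{t:damping}. Choose $T_*$ large. Use \eqref{local} for $T\le T_*$ and Proposition~\ref{p:nonlinear} for $T>T_*$. The bound $\sup_T[\rho]_T\le\delta$ then improves to $C_1\eps+C\delta^2+\delta/8$, with $C_1\ge1$. For $\delta=4C_1\eps$ and small $\eps$, this is at most $\delta/2$. By continuity in $t^*$, the solution is global and $\sup_T[\rho]_T\le\delta$.

Finally, $L^2H^k\cap H^1H^{k-3}\subset C^0H^{k-3/2}$, and $H^{k-1/2}(\Sigma)\subset C^{k-2}(\Sigma)$. Apply this on $[t/2,t]$, and use \eqref{local} for $t\le2$. We find that the hypothesis of Proposition~\ref{p:nonlinear} implies
\begin{equation}\label{Epoint}
\|E(t)\|_{C^{k-2}}\lesssim\|E(t)\|_{H^{k-1/2}}\lesssim\delta(1+t)^{-2}.
\end{equation}
The rest of this section proves the two propositions.

\subsection{The expanding maps and their distortion}

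We study the equation $\nabla_s\dot X=F(s,X)$ on the universal cover $\tS$, for $0\le s\le t$. Let $0<s_*\le t$, $\hat s=s+s_*$ and $L\ge1$. Let the \emph{window} $W$ be either empty or an interval $[t_1,t]\subset[t/2,t]$ of length at most $D$. Put
\[
\varpi(s)=\hat s^{-2}+D^{-2}\mathbf 1_W(s).
\]
Let $F_\theta(s,\cdot)$ be a family of gradient fields on $\Sigma$, piecewise continuous in $s$, and independent of the finite-dimensional parameter $\theta$ for $s\notin W$. We call it \emph{admissible} if
\begin{equation}\label{adm}
|F|+|\nabla F|\le c_0\varpi,\qquad|\partial_\theta^i\nabla^jF|\lesssim\varpi\cdot\big(L(t/\hat s)^{1/4}\big)^{i+j-1}\quad(i+j\ge1),
\end{equation}
where $c_0$ is a small constant. A conclusion about $j$ derivatives will use \eqref{adm} only up to order $j+1$. The restriction of an admissible family to $[0,s]$ is admissible, with $L$ replaced by $L_s=L(t/s)^{1/4}$ and $s_*$ by $\min(s_*,s)$.

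We fix $X(0)=x$ and vary $y=X(t)$ and $\theta$. Let $\alpha$ be a word of length $|\alpha|\ge1$ in the coordinates of $\theta$ and the normal coordinates of $y$. Write $J_\alpha$ for the corresponding iterated covariant derivative of $X$. A prime denotes $\nabla_s$, and $\wedge$ is the area form.

\begin{lem}\label{l:variation}
Let $F$ be admissible. For all $x,y\in\tS$ there is exactly one trajectory with $X(0)=x$ and $X(t)=y$. Suppose $r\ge|\dot X(t)|+1/t$, and also $r\gtrsim1/D$ if $W\ne\emptyset$. Then for $|\alpha|=j$,
\begin{gather}
|J_\alpha(s)|\lesssim L^{j-1}(s/t)^{1/2},\qquad|J_\alpha'|+|\nabla^\alpha\dot X|\lesssim L^{j-1}(r+1/\hat s)(\hat s/t)^{1/2},\label{Jpoint}\\
\int_0^t(t-s)\big(|J_\alpha'|^2+|\nabla^\alpha\dot X|^2+|J_\alpha\wedge\dot X|^2\big)ds\lesssim L^{2j-2}.\label{Jenergy}
\end{gather}
\end{lem}

\begin{proof}
For a field $J$ along a trajectory, with $J(0)=0$, put
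\[
e_J=|J'|+|J\wedge\dot X|,\qquad\|J\|^2=\sup_s\frac ts|J(s)|^2+\int_0^t(t-s)e_J^2\,ds .
\]
Hardy's inequality on $[0,t/2]$ and the supremum bound on $[t/2,t]$ give
\begin{equation}\label{hardy}
\int_0^t(t-s)\varpi|J|^2ds\lesssim\|J\|^2 .
\end{equation}
Let $\mathrm i$ be rotation by a right angle, and suppose that
\begin{equation}\label{jacobi}
J''=\kappa(J\wedge\dot X)\,\mathrm i\dot X+\nabla_JF+Q .
\end{equation}
Integrating $(|J|^2/2)''$ twice, we get
\[
\tfrac12|J(\tau)|^2=\int_0^\tau(\tau-s)\big(|J'|^2-\kappa(J\wedge\dot X)^2+\langle\nabla_JF+Q,J\rangle\big)ds .
\]
The case $\tau=t$ bounds the integral in $\|J\|^2$. The inequality $\tau-s\le(\tau/t)(t-s)$ then bounds the supremum. By \eqref{hardy}, the term $\nabla_JF$ can be absorbed. Thus
\begin{equation}\label{energy}
\|J\|^2\lesssim|J(t)|^2+\int_0^t(t-s)|\langle Q,J\rangle|\,ds .
\end{equation}

We prove $\|J_\alpha\|\lesssim L^{j-1}$ by induction on $j$. Commuting $\nabla_s$ with a parameter derivative produces the operator $\pm\kappa(J\wedge\dot X)\mathrm i$. Hence $J_\alpha$ satisfies \eqref{jacobi}, where $Q$ contains only fields $J_\beta$ with $|\beta|<j$. Its terms are of two kinds.

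\emph{Terms without $F$.} Paired with $J_\alpha$, such a term is a product of derivatives of $\kappa$, inner products and wedge products. Exactly two of the vectors in it are of the form $\dot X$ or $J_\beta'$. It contains at least two wedge products. Indeed, each commutator contributes a wedge and a rotation, and a rotation turns an inner product into a wedge, or conversely.

Let $\perp$ denote the component normal to $\dot X$. We have
\[
|A\wedge B|\le|A^\perp||B|+|A||B^\perp|,\qquad\dot X^\perp=0,\qquad|\dot X||J^\perp|=|J\wedge\dot X| .
\]
Match each factor $\dot X$ with a different wedge that contains no primed field. It follows that the term is bounded by a sum of products of two factors $e_J$ and the lengths of the remaining fields. By Cauchy--Schwarz, it contributes $O(L^{j-1}\|J_\alpha\|)$ to \eqref{energy}.

\emph{Terms with $F$.} These contain one factor $\partial_\theta^i\nabla^mF$, and at least $m$ fields $J_\beta$ with $\sum|\beta|=j-i$. Outside $W$ we have $i=0$, and at least one field is present. The other fields compensate the power of $t/\hat s$ in \eqref{adm}. So the term is $O(\varpi L^{j-|\beta|}|J_\beta|)$ for some $\beta$, and \eqref{hardy} applies. On $W$ the term is $O(D^{-2}L^{j-1})$. The contribution is again $O(L^{j-1}\|J_\alpha\|)$, which completes the induction.

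We have $|\dot X|\lesssim r+1/\hat s$ and $\varpi\lesssim(r+1/\hat s)^2$. If \eqref{Jpoint} is known below order $j$, then \eqref{jacobi} gives
\[
|J_\alpha''|\lesssim L^{j-1}(r+1/\hat s)^2(\hat s/t)^{1/2}.
\]
Interpolating between $J_\alpha$ and $J_\alpha''$ on an interval of length comparable to $(r+1/\hat s)^{-1}$ bounds $J'_\alpha$. Each term of $\nabla^\alpha\dot X-J_\alpha'$ contains a wedge and exactly one factor $\dot X$ or $J_\beta'$. It is therefore bounded by one factor $e_J$ times lengths. This proves \eqref{Jpoint} and \eqref{Jenergy}.

The case $Q=0$ applies to every Jacobi field with $J(0)=0$, along any trajectory. It shows that $\dot X(0)\mapsto X(t)$ is a local diffeomorphism $T_x\tS\to\tS$, whose inverse differential grows at most linearly in $|\dot X(0)|$. So paths lift and the map is a covering. Since $\tS$ is simply connected, it is a diffeomorphism.
\end{proof}

The trajectories starting at $x$ form a \emph{leaf} in phase space. Put
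\[
u(t,y;x)=\dot X(t),\qquad n(t,y;x)=|\det\partial_y\dot X(0)| .
\]
The field $u$ is the $y$-gradient of the action, and
\[
\partial_tu+\nabla_uu=F,\qquad\partial_tn+\dv(nu)=0.
\]
Liouville's theorem gives
\begin{equation}\label{leaf}
\int_{T_y\tS}h(v)\,dv=\int_{\tS}h(u(t,y;x))\,n(t,y;x)\,dx .
\end{equation}
So a velocity average is a superposition of transfer operators. We shall never differentiate with respect to $x$.

\begin{lem}\label{l:distortion}
Let $F$ be admissible and $r=|\dot X(t)|+1/t$. Suppose $rD\ge1$ if $W\ne\emptyset$. Then for $|\alpha|=j\ge1$,
\begin{equation}\label{dist}
|\partial^\alpha\log n|\lesssim L^j\big(\log(2+rt)+r|W|\big).
\end{equation}
If $W=\emptyset$ and $rt\ge2$, then also
\begin{equation}\label{speed}
\big|\nabla_y^j|u|\big|\lesssim L^{j-1}/t .
\end{equation}
\end{lem}

\begin{proof}
We start with \eqref{speed}. On $[t/2,t]$ the speed is comparable to $r$. Let $\omega=\dot X/|\dot X|$, and let $\mathcal L$ be the length of this part of the trajectory. For a first variation $J=\partial X$,
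\[
\frac t2|u|=\mathcal L+\int_{t/2}^t\Big(s-\frac t2\Big)\langle F,\omega\rangle\,ds,\qquad
\partial\mathcal L=\langle J,\omega\rangle\Big|_{t/2}^t-\int_{t/2}^t\frac{\langle J,F^\perp\rangle}{|\dot X|}\,ds .
\]
Differentiating these identities and using \eqref{Jpoint} gives \eqref{speed}.

Let $q=\dv u$. Then
\[
\log(t^2n)=-\int_0^t\big(q(s,X(s))-2/s\big)\,ds.
\]
Lemma~\ref{l:variation}, at final time $s$, bounds $m$ derivatives of $q(s,\cdot)$ by $C(r+1/s)L_s^m$. Hence
\[
|\partial^\alpha[q(s,X(s))]|\lesssim L^j(r+1/s)(s/t)^{1/4}.
\]
This is enough for the ranges $s\le10/r$ and $s\ge t-\max(|W|,1/r)$.

On the remaining interval $I$, the speed is comparable to $r$, and $q$ does not depend on $\theta$. Since $\partial_su=F-|u|\nabla|u|$, estimate \eqref{speed} gives $|\nabla^m\partial_sq|\lesssim L_s^{m+1}r/s$. Write a first variation as $J=\phi\dot X+J^\perp$. Integrating by parts,
\[
\partial\int_Iq(s,X(s))\,ds=\phi q\big|_{\partial I}+\int_I\big(\nabla_{J^\perp}q-\phi'q-\phi\,\partial_sq\big)ds .
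\]
Now apply $j-1$ more derivatives. The boundary term is $O(L^j)$. By Lemma~\ref{l:variation}, the integrand is at most
\[
CL^j\Big((t/s)^{1/4}e(s)+\frac1{rs^2}+\frac{(s/t)^{1/4}}s\Big),\qquad\text{where }\int_0^t(t-s)e(s)^2ds\lesssim1 .
\]
Cauchy--Schwarz now gives \eqref{dist}.
\end{proof}

We shall also need the derivative of a leaf with respect to the field, in a direction $e=-\nabla\phi$. By Hamilton's principle, the derivative of $u$ is
\begin{equation}\label{w}
w(s,z)=-\nabla_z\int_0^s\phi(\tau,X(\tau))\,d\tau ,
\end{equation}
where $X$ joins $(0,x)$ to $(s,z)$. Let $a(s,z)$ be the restriction to the leaf of a transported function with fixed initial data. Then $an$ solves the continuity equation. Write its derivative in the direction $e$ as $Yn$. Along trajectories,
\begin{equation}\label{Y}
\frac{dY}{ds}=-a\dv w-w\cdot\nabla a-a\,w\cdot\nabla\log n,\qquad Y(0)=0 .
\end{equation}
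The derivative of $\int\chi(y,u/r)\,a\,n\,dx$ is
\begin{equation}\label{response}
\int\big(\chi Y+r^{-1}a\,\nabla_v\chi\cdot w\big)\,n\,dx .
\end{equation}

\begin{lem}\label{l:averaging}
Let $I$ be a time interval on which $\|F\|_{C^5}\le c|I|^{-2}$, with $c$ small. Let $M\gtrsim1+r|I|$, and let $\chi\in C_c^\infty(T\Sigma)$ be fixed. Suppose that
\[
\|\psi(s)\|_{L^2}\le p(s),\qquad\|\psi(s)\|_{H^{-4}}\le M^{-4}p(s).
\]
Then, with $dz$ the Liouville measure on trajectories in $\Sigma$,
\[
\int\Big|\int_I\chi(X,\dot X/r)\,\psi(s,X(s))\,ds\Big|^2dz\lesssim\frac rM\int_Ip^2\,ds .
\]
\end{lem}

\begin{proof}
Expand the square. The term with times $s<s'$ is $\langle\psi(s'),\Psi\rangle$, where
\[
\Psi(y)=\int\chi(x,\dot X(s)/r)\,\chi(y,\dot X(s')/r)\,\psi(s,x)\,n\,dx
\]
and the leaves start at time $s$. Apply Lemmas~\ref{l:variation} and~\ref{l:distortion} with $t=s_*=s'-s$. Each derivative in $y$ costs at most $C\lambda$, where
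\[
\lambda=\log(2+r|I|)+\big(r(s'-s)\big)^{-1}.
\]
By Cauchy--Schwarz and Liouville's theorem, $\|\Psi\|_{H^j}\lesssim r^2\lambda^jp(s)$ for $j=0,4$. So the term is at most $Cr^2p(s)p(s')\min(1,\lambda^4M^{-4})$. The integral of the last factor in either time is $O(1/(rM))$. Schur's test completes the proof.
\end{proof}

\subsection{The response of a radial profile}

In this subsection all functions on $\Sigma$ have mean zero.

\begin{lem}\label{l:spherical}
For all $j\ge0$ and $\eta>0$ there is $c>0$ such that
\[
\|e^{c\langle a\rangle}\cS(a)\Phi\|_{H^j(\mathbb R\times\Sigma)}\lesssim\|\Phi\|_{H^{j+\eta}} .
\]
\end{lem}

\begin{proof}
Let $U_l(a)=\zeta(a-l)\cS(a)\Phi$, where the functions $\zeta(\cdot-l)$ form a smooth partition of unity. For bounded $l$ the estimate follows from smoothness of the flow. Since $\cS$ is even, we may assume that $l$ is large and positive. Invariance of Liouville measure gives
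\[
\|U_l\|_{H^m_aL^2_y}\lesssim\|\Phi\|_{H^m}\qquad(m\ge0).
\]
By \eqref{leaf}, with $F=0$ and $t=1$, the Fourier transform of $U_l$ in $a$ is
\[
\widehat U_l(\nu,y)=\int e^{-i\nu|u|}\zeta(|u|-l)\,|u|^{-1}\Phi(x)\,n\,dx .
\]
Lemma~\ref{l:distortion} gives $\|\widehat U_l(\nu)\|_{H^m}\lesssim(\langle\nu\rangle\log l)^m\|\Phi\|_{L^2}$ for every $m$. Use this bound at spatial frequencies above $\langle\nu\rangle^{1+\eta'}$, with $\eta'$ small, and the previous bound at the other frequencies. For every $j'$ we obtain
\[
\|U_l\|_{H^{j'}}\lesssim(\log l)^C\|\Phi\|_{H^{j'+\eta/2}} .
\]
On the other hand, \eqref{mixing} gives $\|U_l\|_{H^{-3}}\lesssim e^{-cl}\|\Phi\|_{H^3}$. Interpolate between these two bounds, giving a small weight to the second, and sum over $l$.
\end{proof}

The trace theorem now yields
\begin{equation}\label{Sdecay}
\|\cS^{(i)}(a)\|_{H^{j+i+0.6}\to H^j}\lesssim e^{-c|a|},
\end{equation}
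and these operators are norm continuous in $a$. The next estimate uses no derivative of the profile. This is what will allow us to sum over all speeds.

\begin{lem}\label{l:profile}
Suppose $\beta'\in L^1(0,\infty)$ and $\beta(\infty)=0$. Then
\[
\|\cK[\beta]\|_{L^2_tH^{j+1.6}\to L^2_tH^j}\lesssim\|\beta\|_\infty .
\]
If moreover $\beta=\beta_1+p\beta_2'$, with $\beta_2$ compactly supported in $(0,\infty)$, then
\[
\|\cK[\beta]\|_{L^2_tH^{j+1.85}\to L^2_tH^j}\lesssim\|\beta\|_\infty^{3/4}\big(\|\beta_1\|_\infty+\|\beta_2\|_\infty\big)^{1/4}.
\]
\end{lem}

\begin{proof}
Let $m(\nu)=\int_0^\infty e^{-i\nu a}\cS'(a)\,da$. At time frequency $\xi\ne0$, the multiplier of $\cK[\beta]$ is
\[
-\int_0^\infty\beta'(p)\,m(\xi/p)\,dp=\int_0^\infty\beta(p)\,\partial_p[m(\xi/p)]\,dp .
\]
Up to constants, $m'$ and $\nu m''$ are the Fourier transforms of $a_+\cS'$ and $(a_+^2\cS')'$. A function in $H^{0.55}(\mathbb R;H^j)$ has an integrable Fourier transform. So Lemma~\ref{l:spherical} gives
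\[
\int\|m'(\nu)\Phi\|_{H^j}\,d\nu\lesssim\|\Phi\|_{H^{j+1.6}},\qquad
\int\|(\nu m')'\Phi\|_{H^j}\,d\nu\lesssim\|\Phi\|_{H^{j+2.6}} .
\]
The first bound and Plancherel's theorem prove the first assertion. One more integration by parts in $p$ bounds the norm from $H^{j+2.6}$ to $H^j$ by $C(\|\beta_1\|_\infty+\|\beta_2\|_\infty)$. Interpolation proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:linear}]
Write $K=K[\mu]$. Since $\mu'(0)=0$, formula \eqref{K}, estimate \eqref{Sdecay} and an integration by parts in $p$ give
\begin{equation}\label{Kdecay}
\|K(s)\|_{H^{j+1.6}\to H^j}+\|sK'(s)\|_{H^{j+1.6}\to H^j}\lesssim(1+s)^{-3}.
\end{equation}
Let $\widehat K$ be the Laplace transform of $K$. For $\operatorname{Re}z\ge0$, the operator $\widehat K(z)(-\Delta)^{-1}$ is compact on $H^j$. It is continuous in $z$ and tends to zero as $|z|\to\infty$.

We show that $-\Delta-\varsigma\widehat K(z)$ is injective. Assume $\mu\ne0$ and $\Phi\neq0$. The function $\langle\cS(a)\Phi,\Phi\rangle$ is a correlation function of the geodesic flow, and it decays exponentially. It therefore equals $\int\cos(a\nu)\sigma(\nu)\,d\nu$, where $\sigma\ge0$ is even and real analytic, and $\int\sigma=2\pi\|\Phi\|_{L^2}^2$. For $\operatorname{Re}z>0$ we get
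\[
\langle(-\Delta-\varsigma\widehat K(z))\Phi,\Phi\rangle=\|\nabla\Phi\|_{L^2}^2+\varsigma\int_0^\infty\frac{\xi^2\,\sigma_1(\xi)}{z^2+\xi^2}\,d\xi,
\quad\sigma_1(\xi)=2\int_0^\infty|\mu'(p)|\,\sigma(\xi/p)\frac{dp}p .
\]
The function $\sigma_1$ is continuous and positive on $(0,\infty)$, because $\sigma$ has isolated zeros. Its integral is $2\pi\mu(0)\|\Phi\|_{L^2}^2$. If $z$ is not real, the imaginary part of the expression is nonzero. This remains true at $z=i\xi\neq0$, where its modulus is $\frac\pi2|\xi|\sigma_1(|\xi|)$. For real $z\ge0$ the expression is positive, by (M).

Hence $I-\varsigma\widehat K(z)(-\Delta)^{-1}$ has a uniformly bounded inverse on the closed half-plane. By the Paley--Wiener theorem, the map $\cN\mapsto\rho$ is causal and bounded on $L^2_tH^j$.

Next conjugate the equation by the weight $\mathsf w(t)=(1+t/\Lambda)^{7/4}$. This changes the convolution operator by at most $C\int(1+s)^{-3}(\mathsf w(s)-1)\,ds$, which tends to zero as $\Lambda\to\infty$. So the map is also bounded with the weight $(1+t)^{7/4}$. Splitting $\cN$ into dyadic pieces in time, we obtain
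\[
\|\rho\|_{T,j}\lesssim\sum_{T'\le T}(T'/T)^{1/4}\|\cN\|_{T',j}.
\]
Finally,
\[
t\partial_t\rho=K*(t\partial_t\Phi)+(K+sK')*\Phi+t\partial_t\cN .
\]
By \eqref{Kdecay}, the same argument bounds $t\partial_t\rho$.
\end{proof}

\subsection{Decomposition in speed and frequency}\label{ss:shell}

We begin the proof of Proposition~\ref{p:nonlinear}. Fix a large constant $R_0$, and let $T\ge R_0$. For $r=2^iR_0/T$, $i\ge0$, choose a radial partition of unity $\chi_r(v)$ with the following properties. Each $\chi_r$ is uniformly smooth in $v/r$. It is supported in $|v|\le2r$, and also in $|v|\ge r/2$ unless $i=0$. We call these ranges of speeds \emph{shells}. Put
\[
R=rT,\qquad G_r=e^{-cr^2},\qquad\fb=(\delta+r^{1/2})G_r,\qquad\fa=\eps G_r+\delta\fb .
\]
The constant $c>0$ may decrease from line to line, so $G_r$ absorbs powers of $1+r$.

Let $f^F$ be the solution of the transport equation with field $F$ and data $f_0$. Suppose that $F$ is admissible with $s_*=1$ and $W=\emptyset$, and that \eqref{adm} holds with an extra factor $\delta$. Then speeds change by $O(\delta/(1+s))$ after time $s$. On a leaf, $f^F-\mu$ equals
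\[
b=g_0(x,\dot X(0))-\int_0^tF\cdot\nabla_v\mu(\dot X)\,ds .
\]
Let $t$ be comparable to $T$, and consider trajectories that end in or next to the shell $r$. We have $|\nabla_v\mu(\dot X)|\lesssim(r+\delta)G_r$. By \eqref{Jpoint} and $t^{-1}\lesssim r$,
\begin{equation}\label{amplitude}
|\nabla_y^jb|\lesssim\big(\eps+\delta(r+\delta+t^{-1/2})\big)G_rL^j\lesssim\fa L^j\qquad(0\le j\le n_0).
\end{equation}

Let $\gamma_*$ be the radial average of $g(T/2)$, so that $|\gamma_*(p)|\lesssim\delta e^{-cp^2}$. Let $\Phi^T(t)=\zeta(t/T)\Phi(t)$, where $\zeta$ is smooth, vanishes below $1/2$, and equals $1$ above $3/4$. Let $K_r[\beta]$ and $\cK_r[\beta]$ be given by \eqref{K} with $\beta'$ replaced by $\chi_r\beta'$. Define
\[
\cK_r=\cK_r[\mu+\gamma_*],\qquad\rho_r=\int\chi_rf\,dv-\text{its mean},\qquad j_r=\int\chi_r\frac vrf\,dv .
\]
Then $\rho=\sum_r\rho_r$ and $\partial_t\rho=-\sum_rr\dv j_r$. The primitive of $\chi_r(\mu+\gamma_*)'$ that vanishes at infinity is $O(\fb)$. So Lemma~\ref{l:profile} gives
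\begin{equation}\label{Kr}
\|\cK_r\|_{L^2_tH^{j+1.6}\to L^2_tH^j}\lesssim\fb .
\end{equation}

\begin{claim}\label{c:shell}
For every shell,
\[
\|\rho_r-\cK_r\Phi^T\|_{T,k}+T\|r\dv j_r+\cK_r\partial_t\Phi^T\|_{T,k-3}\lesssim\fa R^{-1/6}.
\]
\end{claim}

The claim implies Proposition~\ref{p:nonlinear}. Indeed, $\sum_r\fa R^{-1/6}\lesssim\eps+\delta^2+\delta T^{-1/6}$, and $\sum_r\cK_r=\cK[\mu]+\cK[\gamma_*]$. Moreover,
\begin{equation}\label{rest}
\big[\cK[\gamma_*]\Phi^T\big]_T\lesssim\delta^2,\qquad\big[\cK[\mu](\Phi-\Phi^T)\big]_T\lesssim\delta/T ,
\end{equation}
by Lemma~\ref{l:profile} and \eqref{Kdecay} respectively.

It remains to prove the claim. For $N=2,4,\dots$, let $P_N$ be the spectral projection of $\sqrt{-\Delta}$ on $[N,2N)$. Let $P_1$ be the projection on $(0,2)$. We write $\varrho[F]$ for either of the two quantities
\[
P_N\rho_r,\qquad N^{-1}P_N\dv j_r,
\]
computed from $f^F$. Both vanish on radial functions. In both cases, $\langle\varrho[F],\psi\rangle$ is a finite sum of terms
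\begin{equation}\label{pairing}
\iint\chi(y,v/r)\,\tilde\psi(y)\,f^F\,dy\,dv,\qquad\|\tilde\psi\|_{H^j}\lesssim N^j\|\psi\|_{L^2}\quad(j\in\mathbb Z),
\end{equation}
with fixed smooth functions $\chi$. Put
\[
M=N^{1-1/(100k)} .
\]

\subsection{High frequencies}

\begin{lem}\label{l:high}
If $N\gtrsim R^{7/4}$, then $\|\varrho[E]\|_{T,0}\lesssim\fa N^{-k-1/10}$.
\end{lem}

In the lowest shell $R=R_0$, so the lemma covers every $N$ there.

\begin{proof}
Let $E^{\lo}(s)$ be the field obtained by keeping the frequencies of $\Phi(s)$ below $M(T/(1+s))^{1/4}$. By \eqref{Epoint} it is admissible with $L=M$. Combine \eqref{leaf}, \eqref{Jpoint}, \eqref{dist} and \eqref{amplitude}, taking $n_0$ derivatives in $y$. Since $(M/N)^{n_0}=N^{-2k}$, we get
\[
\|\varrho[E^{\lo}]\|_{T,0}\lesssim\fa R^2(M\log R/N)^{n_0}\lesssim\fa N^{-k-1}.
\]

Let $e=E-E^{\lo}$. It remains to bound the derivative of $\varrho$ in the direction $e$, at $F=E^{\lo}+\lambda e$ for $0\le\lambda\le1$. This field is admissible with $L=1$, up to order $k-2$ and for every final time. For dyadic $T'\le T$ and $j=0,1$,
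\begin{equation}\label{ehigh}
\|e\|_{L^2(I_{T'};H^j)}\lesssim\delta\,T'^{-3/2}M^{j-k-1}(T'/T)^{k/4}.
\end{equation}
Let $\Omega$ be the set of trajectories that meet the shell during $I_T$, and let $\|\cdot\|_\Omega$ be the $L^2$ norm on it. During $I_{T'}$, their speed is $O(r')$, where $r'=r+1/T'\lesssim rT/T'$. By Liouville's theorem,
\begin{equation}\label{eint}
\Big\|\int_0^{2T}|e(\tau,X(\tau))|\,d\tau\Big\|_\Omega\lesssim\sum_{T'\le T}r'T'^{1/2}\|e\|_{L^2(I_{T'};L^2)}\lesssim\frac{\delta r}TM^{-k-1}.
\end{equation}
By \eqref{w} and \eqref{Jpoint}, $\|w(s)\|_\Omega$ satisfies the same bound.

\emph{First averaging.} With $B(\tau)=\partial_zX(\tau)$, formula \eqref{w} gives
\[
\dv w(s)=\int_0^s\tr\big(B^*\,\nabla e(\tau,X(\tau))\,B\big)d\tau+O\Big(\int_0^s|e(\tau,X(\tau))|\,d\tau\Big).
\]
Cut $I_{T'}\cap[0,s]$ into $O(r'T')$ intervals $I$ of length at most $1/r'$. Using a fixed partition of unity and local frames on $\Sigma$, write the first integrand as a finite sum of terms $c(\tau)\psi(\tau,X(\tau))$, where $\psi$ is a component of $\nabla e$. By \eqref{Jpoint}, $|c|\lesssim1$ and $|c'|\lesssim|I|^{-1}$, uniformly on $\Omega$.

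Integrate by parts in $\tau$, and apply Lemma~\ref{l:averaging} to subintervals of $I$, with a cutoff that equals $1$ on $\Omega$. The integral over $I$ then has norm at most $C(r'/M)^{1/2}\|e\|_{L^2(I;H^1)}$. Summing over $I$ and $T'$, and using \eqref{ehigh}, gives
\[
\|\dv w(s)\|_\Omega\lesssim\frac{\delta r}TM^{-k-1/2}.
\]
We use the transported function $a=f_0(x,\dot X(0))-\mu(r)$; subtracting the constant $\mu(r)$ does not change $\varrho$. On $\Omega$ we have
\[
|a|\lesssim\fb,\qquad|\nabla a|\lesssim\fb(1+1/s),\qquad|\nabla\log n|\lesssim\log R .
\]
The factor $1/s$ is harmless, because for $s\le1$ the bound \eqref{eint} for $w(s)$ gains a factor $s^{1/2}$. So \eqref{Y} gives
\begin{equation}\label{Yvar}
\int_0^{2T}\Big\|\frac{dY}{ds}\Big\|_\Omega ds\lesssim\fb\,\delta r\,M^{-k-1/2}\log R .
\end{equation}

\emph{Second averaging.} Pair the first term of \eqref{response} with a function $\psi$ of norm one in $L^2(I_T\times\Sigma)$. By \eqref{pairing}, we get terms
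\[
\int_\Omega\int_0^{2T}\frac{dY}{ds}\Big(\int_{\max(s,T)}^{2T}\chi(X,\dot X/r)\,\tilde\psi(t,X(t))\,dt\Big)ds\,dz .
\]
By Lemma~\ref{l:averaging}, the inner integral has norm $O((r/N)^{1/2})$. This bound does not grow with the length of the time interval. Together with \eqref{Yvar}, the contribution to $\|\cdot\|_{T,0}$ is at most
\[
C\fb\delta\,R^{3/2}N^{-1/2}M^{-k-1/2}\log R\lesssim\fa N^{-k-1/10},
\]
because $R^{3/2}\lesssim N^{6/7}$. By \eqref{eint} and Cauchy--Schwarz in $v$, the second term of \eqref{response} contributes $O(\fb\delta RM^{-k-1})$, which is smaller.
\end{proof}

For $N\gtrsim R^{7/4}$, the linear terms in Claim~\ref{c:shell} have frequency $N$ parts of size $O(\fb\delta N^{-0.4})$, by \eqref{Kr}. Summing over these $N$ proves the claim in this range.

\subsection{Low frequencies}\label{ss:low}

Now let $R>R_0$ and $N\le R^{7/4}$. Put $\ell=\log R$, and let $\Pi$ denote a fixed power of $\ell$, which may change from line to line.

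Cover $I_T$ by consecutive intervals of length $1/r$. Fix one of them, with left endpoint $t_0$, and let $t$ belong to it. Define
\[
s_i=t_0-\ell^{2i}/r,\qquad W_i=[s_{i+1},s_i]\quad(1\le i\le k-4).
\]
All the $W_i$ lie in a window $[t-D,t]$ with $D=\Pi/r$. We take $R_0$ so large that $D\le T/4$. For $S\subset\{1,\dots,k-4\}$, let $E_S$ be the field $E$ switched off on $\bigcup_{i\in S}W_i$.

\textbf{Step 1: switching the field off.} Multiply $E$ by $\theta_i\in[0,1]$ on $W_i$. In the parameters $\theta_i\delta D^2/T^2$, this family is admissible with $L=1$. Note that $\delta D^2/T^2=\delta\Pi R^{-2}$. Lemmas~\ref{l:variation} and~\ref{l:distortion} give
\[
\|\partial_{\theta_1}\cdots\partial_{\theta_{k-4}}\varrho(t)\|_{L^2}\lesssim G_rr^2\Pi\,(\delta R^{-2})^{k-4}.
\]
Integrating over the cube, we obtain
\begin{equation}\label{inclexcl}
\varrho[E]=\sum_{S\ne\emptyset}(-1)^{|S|+1}\varrho[E_S]+O_{L^2}\big(\fa\,T^{-2}\,\Pi R^{10-2k}\big).
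\end{equation}
The coefficients in this sum add up to $1$. Since $k\ge60$, we have $\Pi R^{10-2k}\lesssim N^{-k}R^{-2}$.

\textbf{Step 2: loss of memory.} Fix $S\ne\emptyset$, and let $i=\min S$. The field $E_S$ vanishes on $W_i$ and equals $E$ after $s_i$. Write $f^{E_S}(s_{i+1})=\mu+h$. The part $\mu$ is unchanged during $W_i$. We show that $h$ can be replaced by a radial function.

There are finitely many smooth gradient fields $e_l(s,\cdot)$, $0\le s\le1$, with the following property. Let $\Psi_\vartheta$ be the time-one map for the field $\sum\vartheta_le_l$. Then $\vartheta\mapsto\Psi_\vartheta^{-1}(z)$ is a submersion at $\vartheta=0$, for every $z$ with speed in $[1/8,8]$. Indeed, a forcing term in the Jacobi equation can produce any final value of $(J,J')$. Any forcing along a geodesic is the restriction of a time-dependent gradient. Compactness then gives a finite family.

Add to $E_S$ the field $r^2\sum\vartheta_le_l(r(s-s_{i+1}),\cdot)$ on $[s_{i+1},s_{i+1}+1/r]$, with $|\vartheta|\le R^{-2k}$. The contribution of $h$ to \eqref{pairing} is represented by
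\[
\int\chi(y,u/r)\,b(s_{i+1},X(s_{i+1}))\,n\,dx.
\]
By \eqref{amplitude} and Lemmas~\ref{l:variation} and~\ref{l:distortion}, the added field changes this integral by $O(\fa r^2\Pi R^{-2k})$.

Now average over $\vartheta$ with a smooth probability density at scale $R^{-2k}$. At time $s_{i+1}+1/r$, the function $h$ becomes a function $h^\sharp$. By the submersion property, its derivatives of order $j$ in $(x,v/r)$ are $O(\fa R^{2kj})$ for speeds in $[r/4,4r]$. Let $\gamma_S$ be its radial average.

Pull the test function in \eqref{pairing} back to time $s_i$. It is supported at speeds in $[r/3,3r]$. By Gronwall's inequality, its $C^1$ norm in $(x,v/r)$ is $O(N^3e^{C\ell^{2i}}\|\psi\|_{L^2})$. During the rest of $W_i$, these particles travel freely for a distance at least $\ell^{2i+2}/4$. Apply \eqref{mixing} on each level set of the speed. Replacing $h^\sharp$ by $\gamma_S$ causes an error of at most
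\[
C\fa r^2R^{2k}N^3e^{C\ell^{2i}-c\ell^{2i+2}}\lesssim\fa r^2R^{-2k}.
\]

Let $\Gamma$ be $\mu+\gamma_S$, cut off smoothly so that it is supported in $[r/4,4r]$ and unchanged on $[r/3,3r]$. Let $\varrho_S[F]$ be the value of $\varrho$ for the solution that equals $\Gamma$ at time $s_i$ and then moves in the field $F$. We have shown that $\varrho[E_S]=\varrho_S[E]$, up to an error no larger than the one in \eqref{inclexcl}.

\textbf{Step 3: linearization.} We have $\varrho_S[0]=0$. Let $\varrho_S^{\lin}$ be the derivative of $\varrho_S$ at $F=0$, and put $\mathcal Q=\varrho_S-\varrho_S^{\lin}$.

Since $\Gamma$ is invariant under the free flow, we may start the leaves at time $s_i-\Lambda$, with no field before $s_i$. Take $\Lambda=R^{2k}/r$. Then $|\Gamma^{(j)}|\lesssim G_r\Lambda^j$. By \eqref{speed}, all derivatives of $|u|$ at time $s_i$ are $O(1/\Lambda)$. So all derivatives of $a=\Gamma(|u|)$ along the leaves are $O(G_r)$. The logarithm in \eqref{dist} is still $O(\ell)$.

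This time let $E^{\lo}$ keep the frequencies of $\Phi$ below $M$, and put $e=E-E^{\lo}$. Apply Lemmas~\ref{l:variation} and~\ref{l:distortion} to the family $\theta E^{\lo}$ on $[s_i,t]$, with $L=M$ and $\theta$ rescaled as in Step~1. Take two derivatives in $\theta$ and $n_0$ derivatives in $y$. This gives
\[
\|\mathcal Q[E^{\lo}](t)\|_{L^2}\lesssim G_rr^2\Pi\,(\delta R^{-2})^2N^{-k}.
\]
Next,
\[
\mathcal Q[E]-\mathcal Q[E^{\lo}]=\int_0^1\!\!\int_0^1\partial_\theta\big(\mathrm d\varrho_S[\theta(E^{\lo}+\lambda e)]\,e\big)\,d\theta\,d\lambda .
\]
Differentiate \eqref{w}, \eqref{Y} and \eqref{response} once in $\theta$, now with $L=1$. At most two derivatives fall on $e$. The resulting integrand with respect to $n\,dx$ is at most
\[
CG_r\,\delta R^{-2}\,\frac\Pi r\int_{s_i}^t\sum_{j\le2}|\nabla^je(\tau,X(\tau))|\,d\tau .
\]
By Cauchy--Schwarz and Liouville's theorem,
\[
\|\mathcal Q[E](t)-\mathcal Q[E^{\lo}](t)\|_{L^2}\lesssim G_r\,\delta R^{-2}\,\Pi\,r\int_{t-D}^t\|e(\tau)\|_{H^2}\,d\tau .
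\]
Use Young's inequality in $t$, and $\|e\|_{L^2([T/2,2T];H^2)}\lesssim\delta T^{-3/2}M^{1-k}$. Steps 1--3 together yield
\begin{equation}\label{lowerr}
\Big\|\varrho[E]-\sum_{S\ne\emptyset}(-1)^{|S|+1}\varrho_S^{\lin}[E]\Big\|_{T,0}\lesssim\fa\,\Pi R^{-2}N^{1.01-k}.
\end{equation}
For the first term of Claim~\ref{c:shell}, we multiply this by $N^k$. For the second, we multiply it by $RN^{k-2}$. In both cases the sum over $N\le R^{7/4}$ is $O(\fa R^{-1/6})$.

\textbf{Step 4: freezing the profile.} In the two cases of $\varrho$, the term $\varrho_S^{\lin}[E]$ equals
\[
P_N\cK_r[\mu+\gamma_S](\mathbf 1_{[s_i,\infty)}\Phi)\qquad\text{or}\qquad-(Nr)^{-1}P_N\,\partial_t\cK_r[\mu+\gamma_S](\mathbf 1_{[s_i,\infty)}\Phi).
\]
The second formula is the continuity equation of the linearized problem. Its time derivative falls on $\Phi$, apart from a boundary term $K_r[\mu+\gamma_S](t-s_i)\Phi(s_i)$. Let $\gamma$ be $\gamma_S$ or $\gamma_*$. An integration by parts in $p$ and \eqref{Sdecay} give
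\[
\|K_r[\mu+\gamma](s)\|_{H^3\to L^2}\lesssim\fb\,r\,e^{-crs}.
\]
Since $r(t-s_i)\ge\ell^2$, the boundary term is $O(\fa T^{-2}R^{-2k})$ in the normalization of $\varrho$. The same bound holds for the effect of replacing $\mathbf 1_{[s_i,\infty)}\Phi$ by $\Phi^T$, or $\mathbf 1_{[s_i,\infty)}\partial_t\Phi$ by $\partial_t\Phi^T$. It remains to replace $\gamma_S$ by $\gamma_*$.

The flows preserve volume. The field $E_S$ changes speeds by $O(\delta/T)$ after time $T/2$. The field added in Step~2 changes them by $O(rR^{-2k})$, and it acts on a function of size $O(\delta G_r)$. Comparing the masses between two level sets of the speed, we get
\[
\Big|\int_{p_1}^{p_2}(\gamma_S-\gamma_*)\,p\,dp\Big|\lesssim G_r\,\delta r^2/R\qquad(r/3\le p_1<p_2\le3r).
\]
So on the shell, $\gamma_S-\gamma_*=pB'(p)$ with $|B|\lesssim G_r\delta/R$. The primitive of $\chi_r(\gamma_S-\gamma_*)'$ is
\[
\beta(p)=p(\chi_rB)'-p\chi_r'B+\int_p^\infty\chi_r'(\tilde p)\,\tilde pB'(\tilde p)\,d\tilde p .
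\]
We have $|\beta|\lesssim G_r\delta$. The last two terms are $O(G_r\delta/R)$, by an integration by parts. Lemma~\ref{l:profile} therefore gives
\[
\|\cK_r[\gamma_S-\gamma_*]\|_{L^2_tH^{j+1.85}\to L^2_tH^j}\lesssim G_r\,\delta R^{-1/4}.
\]
Apply this to $\Phi$ with $j=k$, and to $\partial_t\Phi$ with $j=k-3$, both restricted to $[s_i,t_0+1/r]$. As $t_0$ varies, these intervals overlap at most $\Pi$ times. The total contribution to Claim~\ref{c:shell} is $O(G_r\delta^2\Pi R^{-1/4})$.

This proves Claim~\ref{c:shell}, and with it Proposition~\ref{p:nonlinear} and Theorem~\ref{t:damping}.\qed

\section{Proof of Theorem \ref{t:limit}}\label{s:proof2}

From now on $\delta=4C_1\eps$. By \eqref{amplitude}, $|g|\lesssim\eps e^{-c|v|^2}$, so we may assume that $t$ is large. Speeds change by $O(\eps/t)$ after time $t$. Hence, for a Lipschitz radial function $\psi$, the integral $\iint f(t)\psi$ converges at the rate $O(\eps/t)$. This defines $f_\infty$ as the weak-$*$ limit of the radial averages of $f(t)$, and proves the theorem for radial $\psi$.

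We may now assume that the radial average of $\psi$ is zero. Let $t\in I_T$. The shells with $r\le T^{-1/2}$ contribute $O(\eps/T)$ to $\iint g\psi$.

In each of the other shells, switch the field off on $[t-\ell^4/r,t]$. As in Step~1 of Section~\ref{ss:low}, now with a single parameter, this changes $\iint\chi_rf\psi$ by $O(\eps r^2\Pi R^{-2})$. By Step~2, the modified solution can be replaced by a radial function, with a smaller error. Both steps use only one derivative of $\psi$. A radial function integrates to zero against $\chi_r\psi$. The sum of the errors over these shells is $O(\eps T^{-2}(\log T)^C)$.\qed

\section{Proof of Theorem \ref{t:enhanced}}\label{s:proof3}

On functions of mean zero, define
\[
\cA=\int_0^\infty a\,\cS(a)\,da,
\]
and let $\cA$ vanish on constants. This operator gives the density that is produced by the values of $f$ at zero velocity.

\begin{lem}\label{l:positive}
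Let $\kappa\equiv-1$. On an eigenfunction of $-\Delta$ with eigenvalue $\frac14+\lambda^2>0$, the operator $\cA$ is multiplication by
\[
\tfrac12\Big(\Gamma\big(\tfrac14+\tfrac{i\lambda}2\big)\,\Gamma\big(\tfrac14-\tfrac{i\lambda}2\big)\Big)^2>0 ,
\]
where $\Gamma$ now denotes Euler's function. In particular, $\cA$ maps $L^2$ boundedly to $H^1$.
\end{lem}

\begin{proof}
The operator has the radial kernel $a/\sinh a$ on the hyperbolic plane. We use the Selberg transform \cite{Sel}: a radial kernel $\mathsf k$ acts on such an eigenfunction as multiplication by
\[
\sqrt2\int_{\mathbb R}e^{i\lambda s}\int_{|s|}^\infty\frac{\mathsf k(a)\sinh a}{\sqrt{\cosh a-\cosh s}}\,da\,ds .
\]
In our case the integrals converge absolutely, because $|\operatorname{Im}\lambda|<1/2$. Insert
\[
\frac a{\sinh a}=\int_0^\infty\frac{d\tau}{\cosh a+\cosh\tau}.
\]
Integrate in $a$, and substitute $s=p+p'$, $\tau=p-p'$. We get
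\[
\frac\pi{\sqrt2}\iint_{\mathbb R^2}\frac{e^{i\lambda s}\,ds\,d\tau}{\sqrt{\cosh s+\cosh\tau}}
=\pi\Big(\int_{\mathbb R}\frac{e^{i\lambda p}\,dp}{\sqrt{\cosh p}}\Big)^2 .
\]
The last integral is a beta integral, equal to $(2\pi)^{-1/2}\Gamma(\frac14+\frac{i\lambda}2)\Gamma(\frac14-\frac{i\lambda}2)$.
\end{proof}

\emph{Proof of part (a).} Let $\rho^0$ be the mean-zero density of the freely transported $g_0$. For smooth $\psi$ of mean zero,
\[
t^2\langle\rho^0(t),\psi\rangle=\int_0^\infty a\iint g_0(x,a\omega/t)\,\psi(\exp_x(a\omega))\,dx\,d\omega\,da\ \longrightarrow\ \langle\cA g_0(\cdot,0),\psi\rangle ,
\]
by \eqref{mixing} and dominated convergence. So $\mathfrak M(\rho^0)>0$, by Lemma~\ref{l:positive}. Now $\rho^0=\rho^{\lin}-\cK[\mu]\Phi^{\lin}$. By \eqref{Kdecay}, the map $\rho^{\lin}\mapsto\rho^0$ is causal and bounded on $L^2((1+t)^3dt;L^2)$. Hence $\mathfrak M(\rho^0)\lesssim\mathfrak M(\rho^{\lin})$.\qed

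\medskip

For part (b), let $t\ge\eps^{-2}$, and put
\[
G=f-\mu(0),\qquad h(t,y)=G(t,y,0).
\]
We have $|G|\lesssim\eps$ for $|v|\le t^{-1/2}$. We shall see that $\int h$ is almost monotone in time. Since it is bounded, the field has to become small.

\begin{lem}\label{l:slow}
There is $c>0$ with the following property. Let $\Psi(y,v)\in T_y\Sigma$ be a $C^1$ field supported in $t|v|\le c$. Then
\[
\Big|\iint\big(tG\dv_x\Psi-\nabla_vG\cdot\Psi\big)\,dy\,dv\Big|\lesssim\eps t\iint(\eps+t|v|)\big(|\Psi|+|\nabla_x\Psi|\big)\,dy\,dv .
\]
\end{lem}

\begin{proof}
Take a trajectory with final velocity $v$, and let $\nu=\eps+t|v|$. Its speed at time $s$ is $O(\nu/s)$. On its leaf, $A=\nabla u$ satisfies the Riccati equation $A'+A^2=O(\nu/s^2)$, and $sA\to I$ as $s\to0$. Hence $sA=I+O(\nu)$. Differentiating the equations for $A$ and $\log n$ gives
\[
(\nabla A)'+\frac{3+O(\nu)}s\nabla A=O(\nu/s^2),\qquad(\nabla\log n)'+A\nabla\log n=-\nabla\tr A .
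\]
By Lemmas~\ref{l:variation} and~\ref{l:distortion}, $s\nabla A$ and $\nabla\log n$ are bounded as $s\to0$. So $t|\nabla A|+|\nabla\log n|\lesssim\nu$ at time $t$. The restriction $a$ of $G$ to the leaf satisfies $|a|\lesssim\eps$. By \eqref{Jpoint}, $|\nabla a|\lesssim\eps t^{-1/2}\le\eps^2$.

On each leaf, the integral of $\dv_y\big(a\,n\,A^{-1}\Psi(y,u)\big)$ vanishes. Expand this divergence, and integrate over $x$ in a fundamental domain. We obtain
\[
\iint\Big(G\dv_v\Psi+G\tr(A^{-1}\nabla_x\Psi)+\big(G\dv A^{-1}+GA^{-1}\nabla\log n+A^{-1}\nabla a\big)\cdot\Psi\Big)dy\,dv=0 .
\]
Inserting the bounds above proves the lemma.
\end{proof}

Apply the lemma with $\Psi$ equal to $\psi(y)E$ times a radial approximate identity in $v$. Since $\partial_th=-E\cdot\nabla_vG(t,\cdot,0)$, we get
\begin{equation}\label{hevol}
t\frac d{dt}\langle h,\psi\rangle=-\langle h,\dv(\psi\,t^2E)\rangle+O(\eps^3\|\psi\|_{C^1}).
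\end{equation}
Let
\[
\mathcal B=\big(I+2\pi\varsigma\mu(0)(-\Delta)^{-1}\big)^{-1}
\]
on functions of mean zero. By (M), it is bounded and positive. It commutes with $\cA$.

\begin{lem}\label{l:closure}
As $\eps\to0$, uniformly in $g_0$,
\[
\limsup_{T\to\infty}\|\rho-t^{-2}\mathcal B\cA h\|_{T,0}=o(\eps).
\]
\end{lem}

\begin{proof}
We first describe $G$ at speeds of order $1/t$. Fix $\phi\in C_c^\infty(T\Sigma)$ and a small $b>0$, and let $t$ be large. Put $\phi_b=\phi\circ\varphi_{1-b}$. The transport equation on $[bt,t]$, in weak form, gives
\[
\iint G(t,y,\xi/t)\,\phi(y,\xi)\,dy\,d\xi=\iint G(bt,y,\xi/t)\,\phi_b(y,\xi)\,dy\,d\xi+O_\phi(\eps^2/b).
\]
Apply Lemma~\ref{l:slow} at time $bt$. It shows that the derivative of $\iint G(bt,y,\lambda\xi/t)\,\phi_b$ with respect to $\lambda\in(0,1]$ is $O_\phi(\eps b)$. So we may replace $G(bt,y,\xi/t)$ by $h(bt,y)$. By \eqref{hevol}, we may then replace $h(bt)$ by $h(t)$. Taking $b=\eps^{1/2}$, we find
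\begin{equation}\label{slowG}
\iint G(t,y,\xi/t)\,\phi\,dy\,d\xi=\iint h(t,y)\,\phi\circ\varphi_1\,dy\,d\xi+O_\phi(\eps^{3/2}).
\end{equation}

Fix a large $R_1$. Use Claim~\ref{c:shell} for $R>R_1$, Lemma~\ref{l:profile} for $\sum_{R\le R_1}\cK_r$, and \eqref{rest}. This gives
\[
\limsup_{T\to\infty}\Big\|\cN-\sum_{R\le R_1}\rho_r\Big\|_{T,0}\lesssim\eps R_1^{-1/6}+\eps^2 .
\]
Let $\psi$ be a nonconstant eigenfunction. Apply \eqref{slowG} with $\phi=\psi(y)\sum_{R\le R_1}\chi_r(\xi/t)$; for $t\in I_T$ these functions form a bounded family. By \eqref{Sdecay},
\[
t^2\sum_{R\le R_1}\langle\rho_r,\psi\rangle=\langle\cA h,\psi\rangle+O_\psi(\eps e^{-cR_1})+O_{\psi,R_1}(\eps^{3/2}).
\]
Both $\cN$ and $t^{-2}\cA h$ are $O(\eps)$ in the norm $\|\cdot\|_{T,1}$. So their $L^2$ distance is determined by finitely many eigenfunctions, up to an arbitrarily small multiple of $\eps$. Choose these eigenfunctions first, then $R_1$, and then let $\eps\to0$. We get
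\[
\limsup_{T\to\infty}\|\cN-t^{-2}\cA h\|_{T,0}=o(\eps).
\]

Finally, $\int_0^\infty K[\mu](s)\,ds=-2\pi\mu(0)I$. By \eqref{Kdecay} and the bound on $t\partial_t\rho$,
\[
\|\cK[\mu]\Phi+2\pi\mu(0)\Phi\|_{T,0}\lesssim\eps/T.
\]
So $\|\rho-\mathcal B\cN\|_{T,0}\to0$, which proves the lemma.
\end{proof}

\emph{Proof of part (b).} Take $\psi=1$ in \eqref{hevol}. Since $\dv E=\varsigma\rho$,
\[
t\frac d{dt}\int h\,dy=-\varsigma\langle h,t^2\rho\rangle+O(\eps^3).
\]
As $\int h$ is bounded, the logarithmic time averages of $\langle h,t^2\rho\rangle$ are eventually $O(\eps^3)$. By Lemma~\ref{l:closure} and $\|h\|_{L^2}\lesssim\eps$, the upper limit of the averages of $\langle h,\mathcal B\cA h\rangle$ is $o(\eps^2)$.

The operator $\mathcal B\cA$ is bounded and nonnegative, by Lemma~\ref{l:positive}. Hence
\[
\|\mathcal B\cA h\|_{L^2}^2\lesssim\langle h,\mathcal B\cA h\rangle.
\]
A second use of Lemma~\ref{l:closure} gives $\mathfrak M(\rho)=o(\eps^2)$.\qed

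\section{Concluding remarks}\label{s:remarks}

\subsection{Choice of the norm $[\,\cdot\,]_T$}

The norm is of $L^2$ type in space because the gain in Lemma~\ref{l:averaging} is an $L^2$ phenomenon. It is of $L^2$ type in time because Lemma~\ref{l:profile} then requires only a bound on the radial profile. Estimating $K[\gamma_*]$ in absolute value would lose a logarithm. The supremum over $T$ accommodates the exact rate $t^{-2}$. The derivative $t\partial_t$ supplies the pointwise bound \eqref{Epoint}, which the distortion estimates need.

The exponent $7/4$ lies between two thresholds. Switching the field off is effective for $N\ll R^2$, and averaging is effective for $N\gg R^{3/2}$. These ranges overlap because Lemma~\ref{l:averaging} holds over the whole interval $I_T$. Averaging only over times $1/r$ would require $N\gg R^2$.

\subsection{Relation to other works and open problems}

Our theorems do not contain the result of \cite{CHR}. That result covers Anosov metrics with some positive curvature, in every dimension, and gives an exponential rate for its class of data. We used the sign of the curvature in \eqref{energy}, and we do not know whether the Anosov property alone suffices. The number $n_0$ is very large, and we have not tried to reduce it.

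Theorem~\ref{t:enhanced} is an averaged statement, and it is limited to constant curvature. Dropping the errors in \eqref{hevol} and Lemma~\ref{l:closure} leads formally to the closed equation
\[
t\,\partial_th+\varsigma\,\nabla(-\Delta)^{-1}\mathcal B\cA h\cdot\nabla h=0
\]
for the density at zero velocity. This suggests that $t^2E(t)\to0$ for every small solution on a hyperbolic surface, which we have not proved. In variable curvature we do not know whether $\cA$ is positive. If it is not, then $t^2E$ might have nontrivial dynamics on the time scale $\log t\sim1/\eps$.

\end{document}
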